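\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry,hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\def\Qp{\mathbb{Q}_p}\def\Zp{\mathbb{Z}_p}\def\Z{\mathbb{Z}}
\def\bZp{\breve{\mathbb{Z}}_p}\def\bQp{\breve{\mathbb{Q}}_p}
\def\cO{\mathcal{O}}\def\cS{\mathcal{S}}\def\cG{\mathcal{G}}\def\cM{\mathcal{M}}
\def\cQ{\mathcal{Q}}\def\cK{\mathcal{K}}\def\cF{\mathcal{F}}\def\cC{\mathcal{C}}
\def\cT{\mathcal{T}}\def\V{\mathbf{V}}\def\tD{\widetilde{\mathbf{D}}}\def\PP{\mathbb{P}}
\def\st{\mathsf{t}}\def\sm{\mathsf{m}}\def\sz{\mathsf{z}}\def\sF{\mathsf{F}}
\def\red{\mathrm{red}}\def\ox{\otimes}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\JL}{JL}
\DeclareMathOperator{\Nrd}{Nrd}\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\Hom}{Hom}
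\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Spa}{Spa}\DeclareMathOperator{\Div}{Div}\DeclareMathOperator{\cInd}{c-Ind}

\title{The $p$-adic Jacquet--Langlands correspondence\\ as a theta correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $D$ be the quaternion division algebra over $\Qp$. The top local cohomology of the infinite level Lubin--Tate ring of height $2$ is a representation of $\GL_2(\Qp)\times D^\times$. We show that it is a Weil representation, so that a second copy of $\GL_2(\Qp)$ acts on its derived coinvariants. This defines a theta lift for $p$-adic representations. We prove that Scholze's functor is the composite of this lift with Colmez's Montr\'eal functor, and we prove a form of Howe duality. It follows that, for every absolutely irreducible two-dimensional Galois representation $\rho$, the lift of the Banach representation $\Pi(\rho)$ is $\Pi(\rho)\widehat\ox\JL(\rho)$. This is a $p$-adic analogue of Shimizu's theorem. The proofs are local and work for every prime $p$.
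\end{abstract}

\tableofcontents

\section{Introduction}
Fix a prime $p$ and a large finite extension $E/\Qp$ with ring of integers $\cO$. Put $G=\GL_2(\Qp)$, and let $D$ be the quaternion division algebra over $\Qp$. There are two ways to attach Galois representations to a $p$-adic representation $\pi$ of $G$. Colmez's functor $\V$ \cite{Col} restricts $\pi$ to the mirabolic subgroup and produces a $(\varphi,\Gamma)$-module. Scholze's functors $S^j$ \cite{Sch18} take cohomology of the Lubin--Tate tower, and their values carry an action of $D^\times$ as well. The first gives the $p$-adic Langlands correspondence, and the second is the candidate for a $p$-adic Jacquet--Langlands correspondence.

The two constructions have been compared through Shimura curves and patching \cite{Sch18,CK,Pa22,DPS}. In this way Liu and Wang \cite{LW} showed, for $p\ge5$, that $S^1(\Pi(\rho))=\rho\ox\JL(\rho)$ for a Banach representation $\JL(\rho)$ of $D^\times$. For $\rho$ de Rham and of global origin, Li, Su and Wu \cite{LSW} described the locally analytic vectors of $\JL(\rho)$ by tensoring the compactly supported coherent cohomology of the tower with a smooth representation of $G$. For complex representations there is a structural explanation of the Jacquet--Langlands correspondence, due to Shimizu \cite{Shim}: it is a theta correspondence. This paper proves that the same is true $p$-adically, and that this accounts for the relation between $\V$ and $S^j$.

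Let $k=\overline{\mathbb F}_p$ and $\bZp=W(k)$. By \cite{Wei,SW}, the Lubin--Tate space at infinite level is built from the ring $R=k[[x_1^{1/p^\infty},x_2^{1/p^\infty}]]$, on which $G\times D^\times$ acts. We consider the local cohomology modules
\[\omega/p^n=H^2_{(x_1,x_2)}(W_n(R)).\]
In \S\ref{s:D} we extend the geometric action on them, twisted by a character, to a smooth action of
\[\cG=\{(g,h,d)\in G\times G\times D^\times:\ \det g=\det h\cdot\Nrd d\}.\]
The Weyl element of the middle factor acts by a Fourier transform.

Put $G'=\SL_2(\Qp)$ and embed it in the first factor, so that $\cG/G'=G\times D^\times$. Let $K_0,K_1\subset G'$ be the stabilizers of two adjacent vertices of the tree $\cT$, and let $I=K_0\cap K_1$. For a smooth representation $M$ of $G'$ put
\[R\Gamma_\cT(M)=\mathrm{fib}\bigl(R\Gamma(I,M)\xrightarrow{(\mathrm{cores},-\mathrm{cores})}R\Gamma(K_0,M)\oplus R\Gamma(K_1,M)\bigr).\]
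With complex coefficients $H^1_\cT(M)$ would be the space of coinvariants. For a smooth representation $\pi$ of $G$ on a $p$-power torsion module, we define its \emph{theta lifts} by
\[\Theta^j(\pi)=H^j_\cT(\omega\ox_{\Zp}\pi).\]
They are smooth representations of $G\times D^\times$.

As usual in this subject, we discard the pieces on which $G'$ acts trivially. For a representation $Y$ of $G$, let $Y(G')$ be the span of the vectors $gy-y$ with $g\in G'$, and put $Y^{\red}=Y(G')/Y(G')^{G'}$. For a unitary Banach representation $\Pi$ with unit ball $\Pi^0$, put
\[\theta(\Pi)=V_p\bigl(\Theta^1(\Pi/\Pi^0)^{\red}\bigr),\qquad S^1(\Pi)=V_p\bigl(S^1(\Pi/\Pi^0)\bigr),\]
where $V_p=\Hom(\Qp/\Zp,-)[1/p]$.

\begin{theorem}[Theorems \ref{t:factor} and \ref{t:shimizu}]\label{t:main}
Let $p$ be any prime.
\begin{enumerate}
\item[(1)] Let $\pi$ be an admissible smooth representation of $G$ on a torsion $\cO$-module, with a central character. For every $j$, the $G$-representation $\Theta^j(\pi)$ is locally of finite length, and there is a natural $\Gal_{\Qp}\times D^\times$-equivariant isomorphism
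\[\V(\Theta^j(\pi))\cong S^j(\pi)\ox_{\Zp}\bZp.\]
\item[(2)] Let $\rho:\Gal_{\Qp}\to\GL_2(E)$ be continuous and absolutely irreducible, and put $\JL(\rho)=\Hom_{\Gal_{\Qp}}(\rho,S^1(\Pi(\rho)))$. Then $S^1(\Pi(\rho))=\rho\ox_E\JL(\rho)$, and
\[\theta(\Pi(\rho))\cong\Pi(\rho)\,\widehat\ox_E\,\JL(\rho)\,\widehat\ox_{\Qp}\bQp\]
as Banach representations of $G\times D^\times$.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item[(i)] We make no assumption on the Hodge--Tate--Sen weights of $\rho$, on its reduction, or on its global origin. For $p\ge5$ the first equality in (2) is the result of \cite{LW} quoted above. Our proof of it is local, and includes $p=2,3$.
\item[(ii)] We do not determine the subquotients of $\Theta^j(\pi)$ on which $G'$ acts trivially. Nor do we study the size of $\JL(\rho)$, for which see \cite{Pa22,DPS,LW,LSW}.
\end{enumerate}
\end{remark}

The theorem differs from its complex model in two ways.
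\begin{itemize}
\item Shimizu's Weil representation belongs to the triple $(D^\times,D^\times,G)$ or $(G,G,G)$. Our triple $(G,G,D^\times)$ maps to the non-split inner form of $\mathrm{Sp}_8$, to which the classical construction does not apply.
\item Weil representations attached to $p$-divisible groups were introduced by Shin \cite{Shin12}, following Mumford, and $\omega$ is a representation of this kind. Shin proposed a mod $p$ theta correspondence in \cite{Shin}. He found, for pairs of type II, that these representations have too few quotients for the classical definition to work. We use the derived coinvariants $R\Gamma_\cT$ instead.
\end{itemize}

The proof of (1) compares restrictions to the mirabolic subgroup $P$. Colmez's Kirillov model attaches to a Galois representation $V$ a representation $\cK(V)=\tD/\tD^+$ of $P$. We prove the following integral counterpart of the product formulae of \cite[\S2.3]{LSW}. The sign $\approx$ denotes an isomorphism modulo representations on which the unipotent radical of $P$ acts trivially.

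\begin{proposition}[Proposition \ref{p:product}]
For admissible $\pi$ we have $\Theta^j(\pi)\approx\cK(S^j(\pi))\ox_{\Zp}\bZp$ as representations of $P\times D^\times$.
\end{proposition}

To prove (2) we must also relate the two copies of $G$ to each other. We do so by deforming the supersingular $p$-divisible group to an ordinary one, for which the Weil representation is a permutation representation.

\begin{theorem}[Theorem \ref{t:degen}]
As a representation of $\{(g,h):\det g=\det h\}$, the module $\omega/p^n$ is a quotient of a direct sum of copies of the regular representation $\cC_c(G,\Z/p^n)$.
\end{theorem}

\subsection*{Overview}
We construct $\omega$ in \S\ref{s:S} and \S\ref{s:D}, and degenerate it in \S\ref{s:degen}. The product formula is proved in \S\ref{s:product}, using the Kirillov models of \S\ref{s:K} and a descent statement from Appendix \ref{app}. In \S\ref{s:app} we deduce Theorem \ref{t:main} and give an application to the completed cohomology of Shimura curves.

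\subsection*{Notation and conventions}
We write $n(\beta)=\left(\begin{smallmatrix}1&\beta\\0&1\end{smallmatrix}\right)$, $s=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, $N=n(\Qp)$ and $P=\left(\begin{smallmatrix}*&*\\0&1\end{smallmatrix}\right)$. The symbols $\cC$ and $\cC_c$ denote locally constant functions and those of compact support. The character $\varepsilon(a)=a|a|$ of $\Qp^\times$ is identified with the cyclotomic character. We put $C=\mathbb C_p$.

We have $S^j(\pi)=H^j_{\text{\'et}}(\PP^1_C,\cF_\pi)$, where $\cF_\pi$ is the descent of $\pi$ along the Gross--Hopkins map. Our $\V$ is Colmez's covariant functor twisted by $\varepsilon^{-1}$. Thus $\V(\mathrm{St}\ox\chi\circ\det)=\chi$. We denote by $\Pi(\rho)$ the absolutely irreducible admissible unitary Banach representation with $\V(\Pi(\rho))=\rho$. Its central character is $\varepsilon\det\rho$, and its reduction has finite length \cite{Col,CDP}.

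\section{The Weil representation and the Lubin--Tate tower}

\subsection{An integral Schwartz space}\label{s:S}
Let $\mathbb X$ be the $p$-divisible group of a supersingular elliptic curve over $k$, so that $D=\mathrm{End}(\mathbb X)[1/p]$. Let $X$ be its universal deformation over $A=\bZp[[u]]$, with formal coordinate $x$. Let $T=\varprojlim X[p^j]$, a flat affine group scheme, and put
\[\widetilde X=\varinjlim_m p^{-m}T,\qquad X_m=p^{-m}T/p^mT\cong X[p^{2m}].\]
Define $\widetilde\mu$ in the same way from $\mu_{p^\infty}$, and let $\psi:\widetilde\mu\to\mu_{p^\infty}$ be the projection. The Weil pairing gives an alternating pairing $e:\widetilde X\times\widetilde X\to\widetilde\mu$, and $\psi\circ e$ identifies $X_m$ with its Cartier dual.

Consider the modules of principal parts
\[\mathcal P=\bigcup_j\,[p^j](x)^{-1}A[[x]]/A[[x]],\qquad \cS=\varinjlim_{[p]^*}\mathcal P.\]
We view the $m$-th term of the limit as principal parts on $\widetilde X/p^mT\cong X$. Let $\cS_m$ be its submodule generated by $1/[p^{2m}](x)$. This generator identifies $\cS_m$ with $\cO(X_m)$. The $\cS_m$ are direct summands of one another and exhaust $\cS$, so $\cS$ is free over $A$. For an $A$-algebra $B$ and $a\in\widetilde X(B)$ we have operators on $\cS_B=\cS\ox_AB$:
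\[\st_a\phi(z)=\phi(z+a),\qquad \sm_a\phi(z)=\psi(e(z,a))\phi(z).\]

Let $F$ be an algebraic closure of $\mathrm{Frac}\,A$, so that $\widetilde X(F)\cong\Qp^2$. Let $\ell$ be the logarithm of $\widetilde X/T=X$. Taking residues of $\phi\,d\ell$ identifies $\cS_F$ with the Schwartz space $\cC_c(\widetilde X(F),F)$. At a point $y$ of $X[p^{2m}]$ we have $[p^{2m}]'(y)=p^{2m}\log_X'(y)$, so $\cS_m$ becomes $p^{-m}\cO(X_m)$. On the Schwartz space we have the Fourier transform
\[\sF\phi(z)=\int\phi(y)\,\psi(e(y,z))\,dy,\qquad\mathrm{vol}(T(F))=1.\]

\begin{lemma}\label{l:schur}
Let $B$ be an $A$-algebra. Below, $a$ runs over points with values in arbitrary $B$-algebras.
\begin{enumerate}
\item[(1)] $\sF$ preserves $\cS$, and on $\cS_B$ we have $\sF^2=1$ and $\sF\st_a=\sm_a\sF$.
\item[(2)] The vectors of $\cS_B$ fixed by all $\st_a$ with $a\in p^mT$ form the $m$-th term $\mathcal P_B$. Those fixed by all $\sm_a$ with $a\in p^mT$ are the vectors killed by the ideal of $p^{-m}T$. Those fixed by both form $\cS_{m,B}$.
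\item[(3)] A $B$-linear endomorphism of $\cS_B$ which commutes with all $\st_a$ and $\sm_a$ is a scalar.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The different of $\cO(X_m)=A[[x]]/[p^{2m}](x)$ is generated by $p^{2m}$. So the $A$-linear forms on $\cO(X_m)$ are exactly the maps $f'\mapsto p^{-2m}\sum_yf(y)f'(y)$ with $f\in\cO(X_m)$. By Cartier duality, evaluating linear forms on the universal character $\psi(e(\cdot,z))$ is an isomorphism $\cO(X_m)^\vee\to\cO(X_m)$. Each point of $X_m(F)$ has volume $p^{-2m}$, so this says that $\sF\cO(X_m)=\cO(X_m)$. The two identities are classical over $F$. They hold at the universal point of $X_m$ because $X_m$ is flat with \'etale generic fibre.

(2) We may work in $\cS_{m',B}\cong\cO(X_{m'})_B$ with $m'\ge m$. The first assertion is flat descent and the second is Cartier duality. The third follows because the kernel of $[p^{2m}](x)$ on $\mathcal P_B$ is generated by $1/[p^{2m}](x)$.

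(3) By (2) the endomorphism preserves $\cS_{m,B}\cong\cO(X_m)_B$. It is $\cO(X_m)$-linear, since the coefficients of the universal character span $\cO(X_m)$. So it is multiplication by a function. This function is invariant under translations, hence constant.
\end{proof}

Put $\delta(z_1,z_2)=e(z_1,z_2)$, a split quadratic form on $\widetilde X(F)^2$, and let $\cG_0=\{(g,h,1)\}\subset\cG$. The classical Weil representation \cite[\S1]{JL}, \cite{Shim} is the smooth action of $\cG_0$ on $\cC_c(\widetilde X(F)^2,F)$ given by
\begin{equation}\label{e:weil}
\begin{aligned}
(g,\diag(\det g,1))\,\phi(z)&=|\det g|\,\phi(zg),\\
(1,n(\beta))\,\phi(z)&=\psi(\beta\delta(z))\,\phi(z),\\
(1,s)\,\phi(z_1,z_2)&=((\sF\ox\sF)\phi)(z_2,-z_1).
\end{aligned}
\end{equation}
The elements $(c,c)$ with $c\in\Qp^\times$ act trivially.

These operators preserve $\omega_A=\cS\ox_A\cS$, the module of principal parts in two variables. Indeed, pullback of principal parts along $z\mapsto zg$ is the operator $\det(g)^{-1}\phi(zg)$ on Schwartz functions, since $g$ multiplies $d\ell_1\wedge d\ell_2$ by $\det g$. Thus the first operator is
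\begin{equation}\label{e:pull}
\varepsilon(\det g)\cdot(\text{pullback of principal parts along }z\mapsto zg).
\end{equation}
It is an automorphism of $\omega_A$ for $g\in\GL_2(\Zp)$ and for $g=\diag(p,1)$, hence for all $g$. The second operator is multiplication by an integral function, and the third is covered by Lemma \ref{l:schur}(1). So $\cG_0$ acts on $\omega_B=\omega_A\ox_AB$ for every $B$. We put $\omega=\omega_A/u\omega_A$.

\subsection{The action of $D^\times$}\label{s:D}
Let $B$ be an Artinian local $A$-algebra with algebraically closed residue field of characteristic $p$. Then $X_B$ is a disjoint union of formal discs, and $\mathcal P_B$ is the direct sum of their local cohomology groups. This description is functorial for isogenies. Therefore a quasi-isogeny $f$ between two such groups induces isomorphisms $f_*:\phi\mapsto\phi\circ f^{-1}$ between their modules $\cS_B$, and between their modules $\omega_B$.

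\begin{lemma}\label{l:isog}
Suppose that $f$ multiplies the pairing $e$ by $c\in\Qp^\times$. Then $f_*$ commutes with the operators \eqref{e:pull}. For $h\in G'$ we have $f_*\circ(1,h)=(1,h')\circ f_*$, where $h'=\diag(c,1)^{-1}h\diag(c,1)$.
\end{lemma}
\begin{proof}
The first assertion is clear, and so is $f_*n(\beta)f_*^{-1}=n(\beta/c)$. In one variable we have $f_*\st_a=\st_{fa}f_*$ and $f_*\sm_a=\sm_{c^{-1}fa}f_*$. The quasi-isogeny $f'=c^{-1}f$ has multiplier $c^{-1}$. Hence $\sF f_*\sF$ and $f'_*$ conjugate the $\st_a$ and $\sm_a$ in the same way, and by Lemma \ref{l:schur}(3) they differ by a scalar. So $f_*s$ and $sf'_*$ differ by a scalar on $\omega_B$, and
\[f_*\,sn(\beta)s^{-1}f_*^{-1}=s\,n(c\beta)\,s^{-1}.\]
The groups $N$ and $sNs^{-1}$ generate $G'$.
\end{proof}

By rigidity of quasi-isogenies, $d\in D^\times$ acts on $X$ over $A/(p^n,u)=W_n(k)$, with multiplier $\Nrd d$. The group $\cG$ is the semidirect product of the middle copy of $G'$ by $G\times D^\times$. So the lemma gives the following.

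\begin{proposition}\label{p:action}
The action of $\cG_0$ on $\omega/p^n$ extends to a smooth action of $\cG$, compatibly in $n$. With $a=\det g/\Nrd d$, the element $(g,\diag(a,1),d)$ acts as $\varepsilon(a)$ times pullback along $z\mapsto d^{-1}zg$. The elements $(c,c,1)$ and $(c,1,c)$, for $c\in\Qp^\times$, act trivially.
\end{proposition}

The ring $\varinjlim_{[p]^*}W_n(k)[[x_1,x_2]]$ is flat over $\Z/p^n$ and its reduction is the perfection of $k[[x_1,x_2]]$. It is therefore the ring of Witt vectors of length $n$ of this perfection. This gives the description $\omega/p^n=H^2_{(x_1,x_2)}(W_n(R))$ used in the introduction. Write $\psi\circ\delta=1+t$ with $t\in R$. Then $n(\beta)$ acts by the Teichm\"uller lift $[(1+t)^\beta]$, because $\psi(\beta\delta)$ has a compatible system of $p$-power roots.

\subsection{Degeneration to the ordinary locus}\label{s:degen}
Let $\cG_0$ act on functions on $M_2(\Qp)$, or on $G$, by $(g,h)\Phi(w)=\Phi(h^{-1}wg)$.

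\begin{theorem}\label{t:degen}
There are a set $\Sigma$ and a $\cG_0$-equivariant surjection $\cC_c(G,\Z/p^n)^{(\Sigma)}\to\omega/p^n$.
\end{theorem}
\begin{proof}
Let $\kappa$ be the completed algebraic closure of $k((u))$. Put $B^+=W_n(\cO_\kappa)$ and $B=W_n(\kappa)$. These are $A$-algebras through $u\mapsto[u]$.

\emph{Step 1: $\omega/p^n$ is a quotient of $\omega_B/\omega_{B^+}$.} Over $A/(p^n,u^r)$ the identity of $\mathbb X$ lifts uniquely to a quasi-isogeny from $X$ to the constant deformation given by $u=0$. It has multiplier $1$. By Lemma \ref{l:isog} we get $\cG_0$-equivariant isomorphisms $\omega_A/(p^n,u^r)\cong\omega\ox_{\bZp}A/(p^n,u^r)$, compatible in $r$. Hence
\[\omega_B/\omega_{B^+}\cong\omega\ox_{\bZp}B/B^+.\]
The module $B/B^+$ is non-zero and free over $W_n(k)$, which proves the claim.

\emph{Step 2: $\omega_B\cong\cC_c(M_2(\Qp),B)$.} The group $X_\kappa$ is ordinary. By rigidity $X_B$ is quasi-isogenous to $\mu_{p^\infty}\times\Qp/\Zp$. So we may write $z=(q,b)\in\widetilde\mu\times\Qp$, with $\psi(e(z,z'))=q^{b'}q'^{-b}$. By Mahler's theorem the map
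\[\phi\mapsto\Phi,\qquad\Phi(b,c)=\res\bigl(\phi(q,b)\,q^{c}\,dq/q\bigr)\]
is an isomorphism $\cS_B\cong\cC_c(\Qp^2,B)$. Here the residue is well defined on the limit over $[p]^*$, and pullback by $a\in\Qp^\times$ multiplies it by $\varepsilon(a)^{-1}$. We have
\[\st_{(q',b')}\Phi(b,c)=q'^{-c}\,\Phi(b+b',c),\qquad \sm_{(q',b')}\Phi(b,c)=q'^{-b}\,\Phi(b,c+b').\]
By Lemma \ref{l:schur}, $\sF$ is therefore a scalar multiple of the operator which exchanges $b$ and $c$.

In two variables put $w=\left(\begin{smallmatrix}c_2&-c_1\\ b_1&b_2\end{smallmatrix}\right)$. The element $n(\beta)$ multiplies $\phi$ by $q_1^{\beta b_2}q_2^{-\beta b_1}$, so it sends $\Phi(w)$ to $\Phi(n(\beta)^{-1}w)$. The element $s$ sends $\Phi(w)$ to a scalar multiple of $\Phi(s^{-1}w)$. So $N$ and $sNs^{-1}$ act as required, and hence so does the middle copy of $G'$. By the change of variables formula for residues, the operator \eqref{e:pull} sends $\Phi(w)$ to $\Phi(\diag(\det g,1)^{-1}wg)$. This proves that the isomorphism is $\cG_0$-equivariant.

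\emph{Step 3: $\omega_B=\cC_c(G,B)+\omega_{B^+}$.} It is enough to check this modulo $p$, so let $n=1$. We use the following observation. Let $M$ be a torsion-free $\cO_\kappa$-module with a surjective endomorphism $x$, such that each element is killed by a distinguished polynomial in $x$. Then
\begin{equation}\label{e:approx}
M=\bigcup_r\ker x^r+u^lM\qquad\text{for every }l.
\end{equation}
Indeed, for $\phi\in M$ and large $r$ we have $x^r\phi\in u^lM=x^r(u^lM)$.

Let $x$ act on $\cS_{B^+}$ as multiplication by the coordinate of $\widetilde X/T$, and put $y=\sF x\sF$. These operators commute, since $\st_a$ and $\sm_{a'}$ commute for $a,a'\in T$. In characteristic $p$ the series $[p^{j+1}](x)$ is divisible by $[p^j](x)^2$. So $x$ is surjective on each term $\mathcal P_{B^+}$, and $x$ and $y$ are surjective on $\cS_{B^+}$. By Lemma \ref{l:schur}, $\ker y$ is the $0$-th term $\mathcal P_{B^+}$. The module $\ker y^r$ is a successive extension of copies of $\ker y$, so $x$ is surjective on it too.

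Apply \eqref{e:approx} first to $y$ on $\cS_{B^+}$, and then to $x$ on $\ker y^r$. We find that the vectors killed by powers of both $x$ and $y$ are $u$-adically dense in $\cS_{B^+}$. In the coordinates of Step 2, such vectors are supported on $b,c\in\Zp$. Taking tensor squares,
\[\omega_B=\cC(M_2(\Zp),B)+\omega_{B^+}.\]
The points $(1,b')$ lie in $\widetilde X(\kappa)=\widetilde X(\cO_\kappa)$. Hence every translation of $M_2(\Qp)$ preserves $\omega_{B^+}$. We may therefore replace $M_2(\Zp)$ by the coset $p^{-1}+M_2(\Zp)$, which lies in $G$.

The three steps prove the theorem, because $B$ is free over $\Z/p^n$.
\end{proof}

\subsection{Kirillov models}\label{s:K}
A smooth $p$-power torsion representation of $N$ is a module over $\Lambda=W(\mathbb F_p[[t^{1/p^\infty}]])$, with $n(\beta)=[(1+t)^\beta]$. The group $N$ acts trivially exactly when the module is almost zero, that is, killed by $[t]^\alpha$ for all $\alpha>0$. We write $\approx$ for almost isomorphisms. The functor
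\[Y\mapsto Y^\circ=Y(N)/Y(N)^N\]
turns almost isomorphisms into isomorphisms.

Send $1+t$ to a compatible system of primitive $p$-power roots of unity in $C^\flat$. Then $L_0=\mathbb F_p((t^{1/p^\infty}))$ and $L=k((t^{1/p^\infty}))$ are the tilts of the completions of $\Qp(\mu_{p^\infty})$ and $\Qp^{\rm ab}$. Let $\mathscr H_0\supset\mathscr H$ be their absolute Galois groups. For a discrete $p$-power torsion $\Gal_{\Qp}$-module $V$, put
\[\tD=(V(1)\ox W(C^\flat))^{\mathscr H_0},\qquad\tD^+=(V(1)\ox W(\cO_{C^\flat}))^{\mathscr H_0},\qquad\cK(V)=\tD/\tD^+.\]
Following Colmez, $N$ acts through $\Lambda$, and $\diag(p^ra,1)$ with $a\in\Zp^\times$ acts by $\varphi^r\sigma_a$. We have $\cK(V)^\circ=\cK(V)$, since $\cK(V)$ is $[t]$-divisible and $C^\flat/\cO_{C^\flat}$ has no almost zero elements.

Put $Q=W(C^\flat)/W(\cO_{C^\flat})$. By almost purity the higher cohomology of $\mathscr H_0$ or $\mathscr H$ in $V(1)\ox Q$ is almost zero, the functor $\cK$ is almost exact, and $\cK(V)\approx(V(1)\ox Q)^{\mathscr H_0}$. Unramified descent then gives
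\begin{equation}\label{e:unr}
\cK(V)\ox_{\Zp}\bZp\approx(V(1)\ox Q)^{\mathscr H}.
\end{equation}

\begin{lemma}\label{l:kir}
\begin{enumerate}
\item[(1)] If $V$ is finite, then $\cK(V)$ has finite length over $\Zp[P]$, and $\cK(V)\ox\bZp$ has finite length over $\bZp[P]$, modulo almost zero modules.
\item[(2)] The functor $\cK$ is fully faithful.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We treat the second assertion. The first has the same proof with $L_0$ in place of $L$. We may assume $pV=0$. The module is then almost $M/M^+$, where $M=(V(1)\ox C^\flat)^{\mathscr H}$ is a finite-dimensional normed $L$-vector space with unit ball $M^+$. The element $\diag(p,1)$ acts by a semilinear bijection $f$ with $\|fv\|=\|v\|^p$.

A subrepresentation is given by an $\cO_L$-module $M'\supset M^+$ with $fM'=M'$. Let $M''$ be the largest $L$-subspace of $M'$. Then $M'/M''$ is open in $M/M''$ and contains no line. It is thus bounded, as all norms on $M/M''$ are equivalent. Since it is $f$-stable, its elements have quotient norm at most $1$. So $M'\approx M''+M^+$, and the length is at most $\dim_LM$.

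(2) For finite $V$, the module $\tD^+$ is $[t]$-adically complete and $\tD=\tD^+[1/[t]]$. Hence $\tD=\Hom_\Lambda(\Lambda[1/[t]],\cK(V))$. So $P$-equivariant maps correspond to maps of $(\varphi,\Gamma)$-modules, and we conclude by Fontaine's equivalence. For the general case, note that $\cK$ preserves injections and filtered unions. If $V$ is finite, (1) and the equality $\cK(V)=\cK(V)(N)$ show that any map $\cK(V)\to\cK(V')$ lands in $\cK(V'')$ for some finite $V''\subset V'$.
\end{proof}

\subsection{A product formula}\label{s:product}
Let $U$ be the analytic locus of $\Spa(R,R)$, and let $\cM=\{t\ne0\}\subset U$. This is a perfectoid space over $L$, on which $(g,d)$ acts by $z\mapsto dzg^{-1}$.

We recall how $\cM$ gives the Lubin--Tate tower \cite[Theorem 6.4.1]{SW}, in the language of \cite[\S II.2, \S IV.7]{FS}. We have $\Div^1=\Spa L/\Qp^\times$. The map $\Spa C^\flat\to\Div^1$ is a torsor under the Weil group $W_{\Qp}$, where $w$ acts $k$-linearly on $C^\flat$ by $w\varphi^{-\deg w}$. The Lubin--Tate space at infinite level over $C$ is $\cM\times_{\Div^1}\Spa C^\flat$, and its Weil descent datum is the action on the second factor. It is a $G$-torsor over $\PP^1_C$. Consequently $\cM$ is a $G'$-torsor over
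\begin{equation}\label{e:P}
\PP:=(\cM/G)\times_{\Div^1}\Spa L=\PP^1_C/\mathscr H,
\end{equation}
the projective line over the completion of $\Qp^{\rm ab}$.

On each of these spaces let $\cQ_n$ be the \'etale sheaf $W_n(\cO^\flat)/W_n(\cO^{\flat+})$. It is flat over $\Z/p^n$.

\begin{lemma}\label{l:Hc}
There is a $G\times D^\times$-equivariant almost isomorphism
\[R\Gamma_c(\cM,\cQ_n)\approx H^2_{(x_1,x_2)}(W_n(R))[-1].\]
\end{lemma}
\begin{proof}
Put $\mathfrak a=(x_1,x_2)$. There are canonical maps
\[R\Gamma_c(\cM,\cQ_n)\to R\Gamma(U,\cQ_n),\qquad H^2_{\mathfrak a}(W_n(R))=H^1(\mathrm{Spec}\,R\smallsetminus V(\mathfrak a),W_n\cO)\to H^1(U,\cQ_n).\]
We show that both are almost isomorphisms and that $H^i(U,\cQ_n)\approx0$ for $i\neq1$. By d\'evissage we may take $n=1$.

Let $U(r)=\{|t|\le\max(|x_1|,|x_2|)^r\}$, a quasi-compact open subset of $U$. The complements of the $U(r)$ are cofinal among the quasi-compact closed subsets of $\cM$. So the cone of the first map is $\varinjlim_rR\Gamma(U(r),\cQ_1)$. By quasi-compactness, a cohomology class on $U(r)$ comes from the subsheaf of $\cQ_1$ killed by some $\mathfrak a^l$. On $U(r')$ this subsheaf is killed by $t^\alpha$ once $r'\alpha\ge l$. So the cone is almost zero.

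Next cover $U$ by the affinoid perfectoids $U_1=\{|x_2|\le|x_1|\}$ and $U_2=\{|x_1|\le|x_2|\}$. On these and on their intersection, $\cO$ is acyclic and $\cO^+$ is almost acyclic. The quotient $\cO(U_1\cap U_2)/\cO^+(U_1\cap U_2)$ has as a $k$-basis the monomials $x_1^ax_2^b$ with $a,b\in\Z[1/p]$ and $a+b<0$. For $U_1$ we impose in addition $b\ge0$, and for $U_2$ we impose $a\ge0$. So the \v Cech complex has no $H^0$, and its $H^1$ has as a basis the monomials with $a,b<0$. These also form a basis of $H^2_{\mathfrak a}(R)$.
\end{proof}

\begin{proposition}\label{p:product}
Let $\pi$ be an admissible smooth $p$-power torsion representation of $G$. There is a natural $\bZp[P\times D^\times]$-linear almost isomorphism
\[\Theta^j(\pi)\approx\cK(S^j(\pi))\ox_{\Zp}\bZp.\]
\end{proposition}
\begin{proof}
Both sides commute with filtered colimits, so we may assume $p^n\pi=0$. The sheaf $\cF_\pi$ is constant on $\cM$. Hence Proposition \ref{p:descent} and Lemma \ref{l:Hc} give
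\[\Theta^j(\pi)\ox\varepsilon^{-1}\approx H^j(\PP,\cF_\pi\ox\cQ_n).\]
The twist, by a character of $P$, removes the factor $\varepsilon(a)$ in Proposition \ref{p:action}.

We now use Scholze's theorem \cite[Theorem 3.2 and \S4]{Sch18}. It says that $S^j(\pi)$ is admissible for $D^\times$, and that the action of $W_{\Qp}$ extends continuously to $\Gal_{\Qp}$. It also says that, when $p\pi=0$, the map $S^j(\pi)\ox\cO_C/p\to H^j(\PP^1_C,\cF_\pi\ox\cO^+/p)$ is an almost isomorphism. The sheaf $\cQ_1$ is a union of successive extensions of $\cO^+/p$. By the five lemma we get $S^j(\pi)\ox Q\approx H^j(\PP^1_C,\cF_\pi\ox\cQ_n)$. The Hochschild--Serre spectral sequence for \eqref{e:P} almost degenerates, so
\[\Theta^j(\pi)\ox\varepsilon^{-1}\approx(S^j(\pi)\ox Q)^{\mathscr H}.\]

It remains to identify the action. The group $N$ acts through $\Lambda$. By Proposition \ref{p:action}, $(\diag(a,1),d)$ acts by pullback along the automorphism $(d^{-1},a)$ of the fibre product \eqref{e:P}. Choose $w\in W_{\Qp}$ with $a=\varepsilon(w)p^{-\deg w}$. On $S^j(\pi)\ox Q$ this pullback is $dw\ox w\varphi^{-\deg w}$. On $\mathscr H_0$-invariants it equals $d\,\sigma_{\varepsilon(w)}\varphi^{-\deg w}$, which is Colmez's action. Twisting back by $\varepsilon$ and applying \eqref{e:unr} finishes the proof.
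\end{proof}

\section{Applications to the $p$-adic Jacquet--Langlands correspondence}\label{s:app}
Fix a continuous character $\zeta:\Qp^\times\to\cO^\times$. Let $\mathscr A_\zeta$ be the category of smooth representations of $G$ on torsion $\cO$-modules which have central character $\zeta$ and are locally of finite length. Its objects are exactly the unions of admissible representations with this central character. We extend the exact functor $\V$ to $\mathscr A_\zeta$ by colimits. The following facts are known for all $p$.
\begin{enumerate}
\item[(V1)] For $Y$ of finite length there is a natural $P$-equivariant map $\cK(\V(Y))\to Y/Y^{G'}$ with finite kernel and cokernel \cite{Col}, \cite[Chapter III]{CD}. Hence $Y^\circ\cong\cK(\V(Y))$ for all $Y\in\mathscr A_\zeta$.
\item[(V2)] $\V$ is fully faithful on the quotient of $\mathscr A_\zeta$ by the objects on which $G'$ acts trivially \cite{Pa13}, \cite[\S1.1]{PT}.
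\item[(V3)] Let $\mathfrak B$ be a block of $\mathscr A_\zeta$, with $E$ large enough. For each $\gamma\in\Gal_{\Qp}$ there is an element $\sz_\gamma$ of the centre of $\mathfrak B$ which acts on $\V(Y)$ as $\gamma+\zeta\varepsilon^{-1}(\gamma)\gamma^{-1}$, for all $Y\in\mathfrak B$ \cite[Theorem 1.2]{PT}.
\item[(V4)] Injective objects of $\mathscr A_\zeta$ are injective as smooth representations of $\GL_2(\Zp)$ with central character $\zeta$ \cite[Corollary 3.10]{EP}.
\end{enumerate}

\subsection{Scholze's functor and the Montr\'eal functor}
\begin{theorem}\label{t:factor}
For $\pi\in\mathscr A_\zeta$ we have $\Theta^j(\pi)\in\mathscr A_\zeta$. There is a natural $\bZp[\Gal_{\Qp}\times D^\times]$-linear isomorphism $\V(\Theta^j(\pi))\cong S^j(\pi)\ox_{\Zp}\bZp$, where the Galois group acts trivially on $\bZp$.
\end{theorem}
\begin{proof}
We may assume that $\pi$ has finite length. Put $Y=\Theta^j(\pi)$. It has central character $\zeta$ by Proposition \ref{p:action}. Let $K\subset D^\times$ be a compact open subgroup. Taking $K$-invariants preserves almost isomorphisms, so Proposition \ref{p:product} and \eqref{e:unr} give
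\[Y^K\approx\cK(S^j(\pi)^K)\ox\bZp.\]
The group $S^j(\pi)^K$ is finite, and a representation of $G$ which is trivial on $N$ is trivial on $G'$. By Lemma \ref{l:kir}(1), a chain of $(\cO\ox\bZp)[G]$-submodules of $Y^K$ has a bounded number of steps on which $G'$ acts non-trivially. Choose a chain for which this number is maximal. For each such step $Z$, the representation $Z^{\red}$ is irreducible.

Thus $Y^K$ has a finite filtration whose pieces are trivial on $G'$ or irreducible over $k$. By the classification of \cite{BL,Br}, an irreducible smooth $k$-representation with a central character is defined over a finite field and is finitely presented. So each piece lies in $\mathscr A_\zeta$. Finite presentation also implies that $\mathscr A_\zeta$ is closed under extensions with central character $\zeta$. Hence $Y=\bigcup_KY^K$ lies in $\mathscr A_\zeta$.

Now (V1) and Proposition \ref{p:product} give $\cK(\V(Y))\cong Y^\circ\cong\cK(S^j(\pi)\ox\bZp)$. We conclude by Lemma \ref{l:kir}(2), which also gives the linearity for $\bZp[D^\times]$.
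\end{proof}

\subsection{Howe duality}
\begin{theorem}\label{t:howe}
Fix $n$. There is a $G$-equivariant map $\pi^{(\Sigma')}\to\Theta^1(\pi)$, natural in smooth representations $\pi$ killed by $p^n$, with the following property. If $\pi=J[p^n]$ with $J$ injective in $\mathscr A_\zeta$, then its cokernel is killed by $4$.
\end{theorem}
\begin{proof}
We first compute with the regular representation in place of $\omega$. On $\cC_c(G)\ox\pi=\cC_c(G,\pi)$ make the substitution $\Phi'(w)=w\Phi(w)$. Then $(g,h)$ acts by $\Phi'\mapsto h\Phi'(h^{-1}wg)$. In particular the first copy of $G'$ acts by right translations only. The module is acyclic for each compact open $H\subset G'$, with invariants $\cC_c(G/H,\pi)$. Since $\cT$ is a tree,
\[H^1_\cT(\cC_c(G)\ox\pi)=\cC_c(G/G')\ox\pi.\]
As $\det g=\det h$, the group $\cG_0/G'=G$ acts only on the factor $\pi$. The surjection of Theorem \ref{t:degen} now gives the required map.

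Let $M$ be the kernel of that surjection. Since $\omega/p^n$ is flat over $\Z/p^n$, the cokernel of our map embeds in $H^2_\cT(M\ox\pi)$. Suppose $\pi=J[p^n]$, and let $H$ be one of $I,K_0,K_1$. By (V4), $\pi|_H$ is a direct summand of a representation induced from $\{\pm1\}$. The same then holds for $M\ox\pi$. So $H^i(H,M\ox\pi)$ is killed by $2$ for $i>0$, and $H^2_\cT(M\ox\pi)$ is killed by $4$.
\end{proof}

We deduce a local Eichler--Shimura relation.

\begin{corollary}\label{c:ES}
Let $\mathfrak B$ be as in (V3), and let $\sz$ be an element of its centre which kills every object of $\mathfrak B$ on which $G'$ acts trivially. For $\pi\in\mathfrak B$ and $\gamma\in\Gal_{\Qp}$ we have
\[4\,S^1(\sz)\bigl(S^1(\sz_\gamma)-\gamma-\zeta\varepsilon^{-1}(\gamma)\gamma^{-1}\bigr)=0\quad\text{on }S^1(\pi).\]
\end{corollary}
\begin{proof}
Denote the bracket by $\Delta$. We may assume $p^n\pi=0$. Embed $\pi$ in $\pi'=J[p^n]$, with $J\in\mathfrak B$ injective. Theorems \ref{t:howe} and \ref{t:factor} give a map $\V(\pi')^{(\Sigma')}\to S^1(\pi')\ox\bZp$ whose cokernel is killed by $4$. It commutes with the Galois action and with the endomorphisms of $\pi'$. By (V3), $4\Delta=0$ on $S^1(\pi')$.

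So $4\Delta$ maps $S^1(\pi)$ into the image of $S^0(\pi'/\pi)$. By \cite[Proposition 4.7]{Sch18} we have $S^0(\pi'/\pi)=S^0((\pi'/\pi)^{G'})$, and $\sz$ kills this group.
\end{proof}

\subsection{The $p$-adic Shimizu theorem}
\begin{theorem}\label{t:shimizu}
Let $\rho:\Gal_{\Qp}\to\GL_2(E)$ be absolutely irreducible and let $\Pi=\Pi(\rho)$. Then $S^1(\Pi)=\rho\ox_E\JL(\rho)$ and $\theta(\Pi)\cong\Pi\,\widehat\ox_E\JL(\rho)\,\widehat\ox_{\Qp}\bQp$.
\end{theorem}
\begin{proof}
Put $\zeta=\varepsilon\det\rho$. Since $\Pi$ is irreducible, $\Pi/\Pi^0$ lies in a single block $\mathfrak B$. The centre of $\mathfrak B$ acts on $\Pi$ by scalars, and by (V3) the element $\sz_\gamma$ acts by $\tr\rho(\gamma)$.

We first construct an element $\sz$ as in Corollary \ref{c:ES}. An object on which $G'$ acts trivially is a module over the finite $\cO$-algebra $\cO[\Qp^\times]/([a]^2-\zeta(a))$. So, up to a bounded power of $p$, it is a quotient of a direct sum of characters $\chi_i\circ\det$. Here $\chi_i$ runs over the finitely many square roots of $\zeta$ whose reductions belong to $\mathfrak B$. The centre acts by scalars on the parabolic induction of $\chi_i\ox\chi_i$ modulo $p^n$. It therefore acts in the same way on $\chi_i\circ\det$ and on $\mathrm{St}\ox\chi_i\circ\det$. Thus $\sz_\gamma$ acts on $\chi_i\circ\det$ by $(\chi_i+\chi_i\varepsilon^{-1})(\gamma)$. As $\rho$ is irreducible, we can choose $\gamma_i$ at which this differs from $\tr\rho(\gamma_i)$. For large $l$ the element
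\[\sz=p^l\prod_i\bigl(\sz_{\gamma_i}-(\chi_i+\chi_i\varepsilon^{-1})(\gamma_i)\bigr)\]
has the required property, and it acts on $\Pi$ by a scalar $c\neq0$.

By Corollary \ref{c:ES}, $\gamma^2-\tr\rho(\gamma)\gamma+\det\rho(\gamma)=0$ on $S^1(\Pi)$ for all $\gamma$. By \cite{BLR}, $\rho$ identifies the quotient of $E[\Gal_{\Qp}]$ by these relations with $M_2(E)$. Hence $S^1(\Pi)=\rho\ox\tau$, where $\tau=\JL(\rho)$.

Choose invariant lattices $\rho^0=\V(\Pi^0)$ and $\tau^0$. Call two modules isogenous if there are equivariant maps in both directions whose composites are a power of $p$. The representation $S^1(\Pi/\Pi^0)$ is admissible for $D^\times$. So it is isogenous to its maximal divisible submodule, and hence to $\rho^0\ox_\cO\tau/\tau^0$. Put
\[Y=\Pi^0\ox_\cO(\tau/\tau^0)\ox_{\Zp}\bZp.\]
By Theorem \ref{t:factor}, $\V(\Theta^1(\Pi/\Pi^0))$ is isogenous to $\V(Y)$, linearly for $\bZp[D^\times]$.

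Since $G'$ is perfect, the functor $(-)^{\red}$ inverts every map whose kernel and cokernel are trivial on $G'$. So (V2) shows that $\Theta^1(\Pi/\Pi^0)^{\red}$ is isogenous to $Y^{\red}$ as a representation of $G\times D^\times$. Every subquotient of $Y$ on which $G'$ acts trivially is killed by $\sz$, that is, by $c$. Hence $Y^{\red}$ is isogenous to $Y$. Applying $V_p$ gives the theorem.
\end{proof}

\begin{remark}
If $p$ is odd and $\pi$ is absolutely irreducible and supersingular, its block contains no character, and we may take $\sz=1$. The same proof then gives $S^1(\pi)=\V(\pi)\ox\tau$ and $\Theta^1(\pi)^{\red}\cong\pi\ox\tau\ox_{\mathbb F_p}k$ for an admissible representation $\tau$ of $D^\times$.
\end{remark}

\subsection{Completed cohomology of Shimura curves}
Let $S_{K^pK_p}$ be the Shimura curves of an indefinite quaternion algebra over $\mathbb Q$ ramified at $p$, with $K^p$ small. By $p$-adic uniformization, the curve at infinite level is a finite disjoint union of quotients of the Lubin--Tate space by torsion-free cocompact lattices $\Gamma_i\subset G$; see \cite[\S2.1]{LSW}. Put
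\[\widetilde H^1=\varinjlim_{K_p}H^1_{\text{\'et}}(S_{K^pK_p,\overline{\mathbb Q}},\Qp/\Zp),\qquad\Omega=\cInd_\cG^{G\times G\times D^\times}(\omega\ox\Qp/\Zp).\]

\begin{corollary}
There is a $P\times D^\times$-equivariant isomorphism $\cK(\widetilde H^1)\ox\bZp\cong\bigoplus_i(\Omega_{\Gamma_i})^\circ$.
\end{corollary}
\begin{proof}
By \cite[Theorem 6.2]{Sch18}, $\widetilde H^1=\bigoplus_iS^1(\pi_i)$ with $\pi_i=\cC(\Gamma_i\backslash G,\Qp/\Zp)$. Each compact open $H\subset G'$ acts freely on $\Gamma_i\backslash G$. So $\omega\ox\pi_i$ is $H$-acyclic, and its $H$-invariants are the $\Gamma_i$-coinvariants of $\cInd_H^G(\omega\ox\Qp/\Zp)$. Since $\cT$ is connected, the cokernel of $\cInd_I^G\to\cInd_{K_0}^G\oplus\cInd_{K_1}^G$ is $\cInd_{G'}^G$. Thus $\Theta^1(\pi_i)=\Omega_{\Gamma_i}$, and Proposition \ref{p:product} applies.
\end{proof}

By Lemma \ref{l:kir}(2), the coinvariants of the Weil representation therefore determine $\widetilde H^1\ox\bZp$, together with its action of $\Gal_{\Qp}\times D^\times$.

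\appendix
\section{Descent along torsors under $\SL_2(\Qp)$}\label{app}
We first describe $R\Gamma_\cT$ without choosing an edge. Let $M^\bullet$ be a bounded below complex of smooth representations of $G'$ which are acyclic for compact open subgroups. Attach to each simplex of $\cT$ the invariants of its stabilizer in $M^\bullet$, with traces as transition maps. Then $R\Gamma_\cT(M^\bullet)$ is the complex of $G'$-coinvariants of the oriented chains, with the edges in degree $0$. This description shows that $\cG/G'$ acts smoothly on $H^j_\cT(M)$ when $M$ is a smooth representation of $\cG$.

\begin{proposition}\label{p:descent}
Let $\mathcal A$ be a torsion \'etale sheaf on $\PP$. Then $R\Gamma_c(\cM,\mathcal A)$ is naturally a complex of smooth representations of $G'$, and
\[R\Gamma(\PP,\mathcal A)\cong R\Gamma_\cT\bigl(R\Gamma_c(\cM,\mathcal A)\bigr).\]
The isomorphism is natural in $\mathcal A$ and compatible with the automorphisms of $\cM\to\PP$ given by $G\times D^\times$.
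\end{proposition}
\begin{proof}
For a compact open $H\subset G'$, the map $q_H:\cM/H\to\PP$ is a partially proper \'etale map of rigid curves. Put $\mathcal A_H=q_{H!}q_H^*\mathcal A$. The trace maps give a sequence
\[0\to\mathcal A_I\to\mathcal A_{K_0}\oplus\mathcal A_{K_1}\to\mathcal A\to0.\]
On each stalk this is the augmented chain complex of $\cT$, so it is exact. As $\PP$ is proper, $R\Gamma(\PP,\mathcal A_H)=R\Gamma_c(\cM/H,\mathcal A)$ \cite[Chapter 5]{Hub}.

Choose an injective resolution $\mathcal I^\bullet$ of $\mathcal A$, and put $M^\bullet=\varinjlim_H\Gamma_c(\cM/H,\mathcal I^\bullet)$. By continuity of \'etale cohomology \cite[Proposition 14.9]{Sch17}, this complex computes $R\Gamma_c(\cM,\mathcal A)$. Its $H$-invariants are $\Gamma_c(\cM/H,\mathcal I^\bullet)$, and the geometric traces agree with the group-theoretic ones.

It remains to see that each $M^i$ is $H$-acyclic. Let $H'\subset H$ be open and normal, and let $Z\subset\cM/H'$ be closed, quasi-compact and $H$-stable. The covering $\cM/H'\to\cM/H$ is Galois with group $H/H'$, so $\Gamma_Z(\cM/H',\mathcal I^i)$ is an injective $H/H'$-module. Taking the colimit over $Z$ and $H'$ gives the acyclicity. No step depends on a choice, which gives the last assertion.
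\end{proof}

\end{document}
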